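# Local square mean in the hyperbolic lattice point problem in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a lattice acting on hyperbolic $n$-space. We count the points of the orbit $\Gamma z$ in the ball of radius $R$ around $z$. With $V=e^{(n-1)R}$, the classical error term is $V^{n/(n+1)+\epsilon}$. For $n=2$ and $\Gamma=PSL_2(\mathbf Z)$, Biró lowered the exponent from $2/3$ to $9/14$ for the local $L^2$-norm in $z$. We prove a power saving in this norm for every lattice in every dimension. Our exponents are $5/8$, $2/3$, $11/16$ for $n=2,3,4$, and $(5n-5)/(6n-2)$ for $n\ge5$. They stay below $5/6$, while the classical exponent tends to $1$.

## 1. Introduction

**1.1. Statement of the main result.** Let $n\ge2$ and $k=n-1$. Let $\mathbb H=\{z\in\mathbf R^n:z_n>0\}$ be hyperbolic space, with distance $\rho$, volume $d\mu$ and a base point $o$. Let $\Gamma$ be a lattice, that is, a discrete group of orientation-preserving isometries with finite covolume. Cusps and torsion are allowed. Put
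$$N(z,R)=|\{\gamma\in\Gamma:\rho(z,\gamma z)\le R\}|,\qquad V=e^{kR}.$$

Let $\varphi_t(r)$ be the radial eigenfunction of $-\Delta$ with eigenvalue $k^2/4+t^2$ and $\varphi_t(0)=1$. Below $k^2/4$, the spectrum of $-\Delta$ on $L^2(\Gamma\backslash\mathbb H)$ consists of finitely many eigenvalues $k^2/4+t_j^2$, with orthonormal eigenfunctions $u_j$. The main term of the counting problem is
$$M(z,R)=\sum_j m_R(t_j)|u_j(z)|^2,\qquad m_R(t)=\int_{\rho(o,w)\le R}\varphi_t(\rho(o,w))\,d\mu_w .$$
The constant eigenfunction contributes the volume of the ball divided by the covolume. By the work of Selberg for $n=2$, and of Lax and Phillips [L-P] in general,
$$N(z,R)-M(z,R)\ll V^{\frac n{n+1}+\epsilon}.\tag{1.1}$$

**THEOREM 1.1.** *Let $n\ge2$, let $\Gamma$ be any lattice, and let $\Omega\subseteq\mathbb H$ be compact. For $R\ge1$ and $\epsilon>0$ we have*
$$\Big(\int_\Omega\big(N(z,R)-M(z,R)\big)^2d\mu_z\Big)^{1/2}\ll_{\Gamma,\Omega,\epsilon}V^{c_n+\epsilon},\qquad c_n=\max\Big(\frac{3n-1}{4n},\frac{5n-5}{6n-2}\Big).$$

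| $n$ | 2 | 3 | 4 | 5 | $\to\infty$ |
|---|---|---|---|---|---|
| exponent in (1.1) | 2/3 | 3/4 | 4/5 | 5/6 | 1 |
| $c_n$ | 5/8 | 2/3 | 11/16 | 5/7 | 5/6 |

The proof also gives a bound for local averages, which is stronger when $n\ge5$.

**THEOREM 1.2.** *For every lattice $\Gamma$ and every $f\in C_c^\infty(\mathbb H)$ we have*
$$\int_{\mathbb H}f(z)\big(N(z,R)-M(z,R)\big)d\mu_z\ll_{\Gamma,f,\epsilon}V^{\frac{3n-1}{4n}+\epsilon}.$$

**REMARK 1.1.** For $\Gamma=PSL_2(\mathbf Z)$ and $X=2\cosh R$ we have $M(z,R)=3X-6$. So Theorem 1.1 contains the main theorem of Biró [B1], whose exponent is $9/14$. That proof uses class numbers of pairs of quadratic forms. It extends to subgroups of finite index, and it was improved conditionally in [B3]. Remark 1.4 of [B1] asks about general Fuchsian groups. The main point here is that neither arithmetic nor the restriction to dimension two is needed. For example, for every Kleinian lattice the error term $e^{3R/2}$ becomes $e^{(4/3+\epsilon)R}$ in local square mean.

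**REMARK 1.2.** The case $n=2$ of Theorem 1.2 is due to Biró [B2]. For the modular group, Petridis and Risager [P-R] have the better exponent $7/12$. For $n\ge3$, local averages were studied in [C-K] and [K], where the bounds depend on quantum variance estimates. Our results are unconditional.

**REMARK 1.3.** If the centre of the ball moves while the orbit stays fixed, Parseval's identity is available and gives much more; see [H-P] and the almost everywhere bound of [C-D]. Those results do not apply to the diagonal. For a logarithmic improvement of (1.1) at pairs of Heegner points of different discriminants, see [C-C-L-R].

**REMARK 1.4.** We do not reach the exponent $1/2$, which is conjectured for $n=2$. For cocompact $\Gamma$, any exponent below $(3n-1)/4n$ would require power cancellation in sums of $e^{itR}$ over spectral parameters $t$ of size about $V^{1/2n}$. We cannot prove such cancellation.

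**1.2. Outline of the proof.** As in [B1], we compare $N(z,R)$ with a version $N_T(z)$ smoothed in $R$ at scale $1/T$. We take the Fourier transform in $z$, and let $T$ depend on the frequency.

The smoothed error has size at most about $V^{1/2}T^{k/2}$. We show that its part with frequencies above $\lambda$ is smaller by a factor $\lambda^{1/2}$ in square mean. This gain of half a derivative is analogous to the averaging lemma of [G-L-P-S].

The term of $N-N_T$ belonging to $\gamma$ is concentrated near the hypersurface $\rho(z,\gamma z)=R$ and oscillates across it. Terms with different normals are almost orthogonal, as in the angular decomposition of [S-S-S]. This reduces the problem to an upper bound, in square mean, for the number of $\gamma$ with a given normal. We obtain it by cutting the segment from $z$ to $\gamma z$ in two and thickening the pieces in the unit tangent bundle, as in Margulis [M]. In place of mixing we use a weighted Cauchy–Schwarz inequality and volume packing.

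**1.3. Structure of the paper.** Section 2 contains geometric lemmas, and Section 3 the square mean bound just mentioned. The smoothed count is treated in Section 4 and the remainder in Section 5. The two theorems are deduced in Section 6.

We may assume that $R$ is large. Implied constants may depend on $\Gamma$, on $\epsilon$, on fixed compact sets and test functions, and on implied constants in hypotheses. A quantity is *negligible* if it is $O_A(V^{-A})$ for every $A$.

## 2. Geometric lemmas

The aim of this section is Lemma 2.4, which bounds how often a large sphere is almost tangent to its translates under $\Gamma$.

**2.1. Directions.** Let $S$ be the unit sphere of $\mathbf R^n$, and write $|E|$ for the measure of $E\subseteq S$. Let $\theta(z,x)\in S$ be the direction at $z$ of the geodesic towards $x$, where $x$ may be a boundary point. Isometries act on directions by orthogonal maps. The law of cosines reads
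$$\cosh\rho(w,x)=\cosh\big(\rho(z,w)-\rho(z,x)\big)+\tfrac12\sinh\rho(z,w)\sinh\rho(z,x)\,|\theta(z,w)-\theta(z,x)|^2.\tag{2.1}$$
In particular, if $\rho(w,x)\ll1$ and both points are at distance at least $1$ from $z$, then
$$|\theta(z,w)-\theta(z,x)|\ll e^{-\rho(z,w)}.\tag{2.2}$$

**LEMMA 2.1.** *Let $z(u)$, $|u|\le C$, be a unit speed geodesic segment directed towards a boundary point $\zeta$, and let $x$ have distance at least $1$ from it. Each of the two quantities $|\theta(z(u),x)\pm\theta(z(u),\zeta)|$ varies by at most a bounded factor along the segment, and*
$$\frac d{du}\big(\rho(z(u),x)\mp u\big)=\mp\tfrac12|\theta(z(u),x)\pm\theta(z(u),\zeta)|^2 .$$

*Proof.* Let $\alpha$ be the angle between the two directions, and write $\rho=\rho(z(u),x)$. Then $\rho'=-\cos\alpha$, which gives the formula. Also $\alpha'=\sin\alpha\coth\rho$, so $\log\tan(\alpha/2)$ has bounded derivative unless $\alpha$ is identically $0$ or $\pi$. ∎

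**2.2. Counting by volume.** Fix a $\Gamma$-invariant family of disjoint open horoballs on whose complement $\Gamma$ acts cocompactly. It has finitely many orbits, and it is empty if there are no cusps. Let $\ell(p)$ be the distance from $p$ to the complement.

**LEMMA 2.2.** *Uniformly for $p\in\mathbb H$ and $r\ge0$ we have $N(p,r)\ll e^{kr}+e^{kr/2+k\ell(p)}$.*

*Proof.* Write $\ell=\ell(p)$. If $\ell\le1$, then any unit ball contains $\gamma p$ for only $O(1)$ elements $\gamma$. Hence every ball of radius $r$ contains $\gamma p$ for $O(e^{kr})$ elements.

Let $\ell>1$. Take a horoball of the family and move it to $\{z_n>1\}$ by an isometry. The points $\gamma p$ inside it have height $e^\ell$. Counted with multiplicity, $O(1)$ of them lie above any unit cube, as we see by projecting them to the bounding horosphere and using the first case.

Let $t$ be the height of $p$ in these coordinates. If $\rho(p,\gamma p)\le r$, then $t\ge e^{\ell-r}$, and the horizontal distance between the two points is $\ll(te^{\ell+r})^{1/2}$. So this horoball contributes $\ll(te^{\ell+r})^{k/2}$.

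The horoball containing $p$ has $t=e^\ell$ and gives the second term. Every other one has $t\le1$ and lies at distance $\log(1/t)$ from $p$. By disjointness, $O(t_0^{-k})$ of them have $t\ge t_0$. Summing dyadically over $t\ge e^{\ell-r}$ gives $O(e^{kr})$. ∎

**LEMMA 2.3.** *Let $z$ lie in a fixed compact set, let $0<\alpha\le1$ and $D\ge1/\alpha$, and let $Z\subseteq S$ be a union of $P$ caps of radius $\alpha$. The number of $\tau\in\Gamma$ with $\tau z\ne z$ and*
$$\rho(z,\tau z)=2\log D+O(1),\qquad\operatorname{dist}(\theta(z,\tau z),Z)\ll\alpha,\qquad|\theta(z,\tau z)-\theta(z,\tau^{-1}z)|\ll\alpha$$
*is $\ll P(D\alpha)^{2k}+D^k\log 2D$.*

*Proof.* Take a maximal $\alpha$-separated subset of the centres of the caps. In each of these directions take the point $p$ at distance $l=1+\log(1/\alpha)$ from $z$. By (2.1), these points are $\gg1$ apart.

For each $\tau$ in question, both $\theta(z,\tau^{\pm1}z)$ are within $O(\alpha)$ of some $\theta(z,p)$. By (2.1), $p$ is within $O(1)$ of the point at distance $l$ from $z$ towards $\tau z$. Likewise, $\tau p$ is within $O(1)$ of the point at distance $l$ from $\tau z$ towards $z$. Hence $\rho(p,\tau p)\le2\log(D\alpha)+O(1)$. By Lemma 2.2, the number of $\tau$ is
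$$\ll P(D\alpha)^{2k}+(D\alpha)^k\sum_pe^{k\ell(p)}.$$
Since $\ell$ is $1$-Lipschitz, and a ball of radius $l+1$ contains $O(e^{kl})$ points $\gamma z$, we have
$$\sum_pe^{k\ell(p)}\ll\int_{\rho(z,x)\le l+1}e^{k\ell(x)}d\mu_x\ll e^{kl}\int_{\Gamma\backslash\{\ell\le l+O(1)\}}e^{k\ell(x)}d\mu_x\ll le^{kl}.$$
In the last step we used that the cross-section of a cusp at depth $\ell$ has volume $O(e^{-k\ell})$. ∎

**2.3. Almost tangent spheres.** Let $z$ lie in a fixed compact set, and let $0<\eta\le\kappa\le1$ and $Y\ge2$. For $\tau\in\Gamma$, let $E_\tau(\kappa,Y)$ be the set of directions $\theta(z,x)$ of the points $x$ satisfying
$$1\le\rho(z,x),\ \rho(\tau z,x)\le\log Y+O(1),\qquad|\rho(z,x)-\rho(\tau z,x)|\ll\kappa^2,$$
$$|\theta(z,x)-\theta(z,\tau^{-1}x)|\ll\kappa,\qquad|\theta(x,z)-\theta(x,\tau z)|\ll\eta .$$
The constants in this definition are arbitrary but fixed.

**LEMMA 2.4.** *If $Z\subseteq S$ is a union of $P$ caps of radius $\kappa$, then*
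$$\sum_{\tau\in\Gamma}|E_\tau(\kappa,Y)\cap Z|\ll P\kappa^k\big(1+\kappa^{n+1}(\eta Y)^k\big)+\kappa^2\log^2Y .$$

*Proof.* Write $d=\rho(z,\tau z)=2\log D$. The elements with $d$ below a large constant are $O(1)$ in number, and they contribute $O(P\kappa^k)$.

For the other elements take $x$ as in the definition, and put $r=\rho(z,x)$. Formula (2.1) at the vertex $x$ gives $e^{d-2r}\ll\eta^2$. In particular $D\ll\eta Y$. Now apply (2.1) at the vertex $z$ and divide by $\sinh r$. We get
$$\tfrac12\sinh d\;|\theta(z,x)-\theta(z,\tau z)|^2=1-e^{-d}+O(\kappa^2).$$
So $E_\tau(\kappa,Y)$ lies in an annulus about $\theta(z,\tau z)$ of radius $O(1/D)$ and width $O(\kappa^2/D)$. Its measure is therefore $O(\kappa^2D^{-k})$.

The same argument at the vertex $\tau z$ gives $|\theta(z,\tau^{-1}x)-\theta(z,\tau^{-1}z)|\ll1/D$. Thus every $\tau$ that contributes satisfies the angular conditions of Lemma 2.3 with $\alpha=\max(\kappa,1/D)$.

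We split $D$ into dyadic ranges. For $D\le1/\kappa$ we apply Lemma 2.3 to the whole sphere, covered by $O(D^k)$ caps. Such a range contributes $\ll\kappa^2\log2D$. A range with $D\ge1/\kappa$ contributes
$$\ll P\kappa^k\cdot\kappa^{n+1}D^k+\kappa^2\log2D.$$
Summing over $D\ll\eta Y$ completes the proof. ∎

## 3. The number of elements with a given normal

Write $\rho_\gamma(z)=\rho(z,\gamma z)$ and
$$\nu_\gamma(z)=\theta(z,\gamma z)+\theta(z,\gamma^{-1}z).$$
The Euclidean gradient of $\rho_\gamma$ is
$$\nabla\rho_\gamma(z)=-\nu_\gamma(z)/z_n.\tag{3.1}$$
In this section $\eta$ and $\kappa$ satisfy
$$0<\eta\le\kappa\le1,\qquad V\kappa^{n+1}\eta^{3n-1}=1.\tag{3.2}$$
Note that $\eta\le V^{-1/4n}$.

Let $\mathcal E\subseteq S$ be a maximal $\eta/\kappa$-separated set. For $\omega\in\mathcal E$, let $\Lambda_\omega$ be the segment $\{t\omega:\kappa/2\le t\le4\kappa\}$. Any vector is within $O(\eta)$ of only $O(1)$ of these segments. With a fixed constant $C$, put
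$$N_\omega(z)=|\{\gamma\in\Gamma:\ |\rho_\gamma(z)-R|\le\eta^2,\ \operatorname{dist}(\nu_\gamma(z),\Lambda_\omega)\le C\eta\}|.$$

**LEMMA 3.1.** *Assume (3.2). For every compact $\Omega_1\subseteq\mathbb H$ we have*
$$\sum_{\omega\in\mathcal E}\int_{\Omega_1}N_\omega(z)^2d\mu_z\ll R^4V\eta^{4-2n}\kappa^{-2}.$$

*Proof.* Put
$$Y_1=\eta^{-2n/k},\qquad Y_2=\eta^{-1}\kappa^{-(n+1)/k},\qquad r_i=\log Y_i .$$
Then $Y_i\ge1/\eta$, and $r_1+r_2=R$ by (3.2).

Choose a set of boundary points $\zeta$ such that the directions $\theta(o,\zeta)$ form a maximal $\eta$-separated subset of $S$. For $z$ in a compact set, the directions $\theta(z,\zeta)$ are then $\gg\eta$ apart and $O(\eta)$-dense.

Each $\zeta$ gives coordinates $(y,u)$ for $z\in\mathbb H$. Here $y$ is the point where the geodesic through $z$ and $\zeta$ meets the horosphere through $o$ centred at $\zeta$. The number $u$ is the signed distance from $y$ to $z$, positive towards $\zeta$. Fix $C_0$ such that every cylinder
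$$\Omega_\zeta=\{\rho(o,y)\le C_0,\ |u|\le C_0\}$$
contains $\Omega_1$. These cylinders lie in one compact set, and $d\mu\asymp dy\,du$ on them. Whenever $z$ and $\zeta$ occur together below, $(y,u)$ denotes these coordinates.

Let $L=\mathbb H\times S$ be the unit tangent bundle with its invariant measure. Let $\mathcal S^+_{\zeta,y}$ be the set of $(x,v)\in L$ with
$$\rho(y,x)=r_1+O(\eta^2),\qquad\theta(y,x)=\theta(y,\zeta)+O(\eta),\qquad v=-\theta(x,y)+O(\eta).$$
By Lemma 2.1 and (2.2), for any $z=(y,u)\in\Omega_\zeta$ these conditions are equivalent, up to the values of the constants, to
$$\rho(z,x)=r_1-u+O(\eta^2),\qquad\theta(z,x)=\theta(z,\zeta)+O(\eta),\qquad v=-\theta(x,z)+O(\eta).\tag{3.3}$$
Let $\mathcal S^-_{\zeta,z,\omega}$ be the set of $(x,v)\in L$ with
$$\rho(z,x)=r_2+u+O(\eta^2),\qquad\operatorname{dist}\big(\theta(z,x)+\theta(z,\zeta),\Lambda_\omega\big)\ll\eta,\qquad v=\theta(x,z)+O(\eta).\tag{3.4}$$
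The constants defining the two sets are fixed large enough for Claim A below.

Let $F^+_{\zeta,y}$ and $F^-_{\zeta,z,\omega}$ be the sums of the indicator functions of the $\Gamma$-translates of these sets. It is essential that $F^+_{\zeta,y}$ does not depend on $u$. Finally put
$$W_{\zeta,y}=\frac{\eta^2}{\kappa^2}+\int_{-C_0}^{C_0}\sum_{\omega\in\mathcal E}F^-_{\zeta,(y,u),\omega}\,du.\tag{3.5}$$

**CLAIM A.** For $z\in\Omega_1$ we have
$$N_\omega(z)\ll\eta^{-2n}\sum_\zeta\int_{\Gamma\backslash L}F^+_{\zeta,y}F^-_{\zeta,z,\omega}.$$

*Proof of Claim A.* Let $\gamma$ be counted by $N_\omega(z)$, and choose $\zeta$ with $\theta(z,\zeta)=\theta(z,\gamma z)+O(\eta)$. Let $p$ be the point of the segment $[z,\gamma z]$ at distance $r_1-u$ from $z$. Consider the points $x$ whose displacement from $p$ is at most $\eta^2$ along the segment and at most $\eta$ orthogonally to it.

The functions $\rho(z,\cdot)$ and $\rho(\gamma z,\cdot)$ have bounded Hessians near $p$. Their gradients at $p$ are opposite and tangent to the segment. Hence
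$$\rho(z,x)=r_1-u+O(\eta^2),\qquad\rho(\gamma z,x)=r_2+u+O(\eta^2),\qquad\theta(x,z)+\theta(x,\gamma z)=O(\eta).$$
By (2.2) we also have
$$\theta(z,x)=\theta(z,\gamma z)+O(\eta),\qquad\theta(z,\gamma^{-1}x)=\theta(z,\gamma^{-1}z)+O(\eta).$$
So $(x,v)\in\mathcal S^+_{\zeta,y}\cap\gamma\mathcal S^-_{\zeta,z,\omega}$ whenever $|v+\theta(x,z)|\le\eta$. This intersection therefore has measure $\gg\eta^{2k+2}=\eta^{2n}$. Summing over $\gamma$ and unfolding proves the claim.

**CLAIM B.** We have
$$\sum_\zeta\int_{\rho(o,y)\le C_0}\int_{\Gamma\backslash L}(F^+_{\zeta,y})^2\,dy\ll R^2Y_1^k\eta^{n+1}.$$

*Proof of Claim B.* Insert an integration over $|u|\le C_0$. It is then enough to prove the same bound, for fixed $z$, for
$$\sum_{\zeta:\,z\in\Omega_\zeta}\ \sum_{\tau\in\Gamma}\operatorname{vol}\big(\mathcal S^+_{\zeta,y}\cap\tau\mathcal S^+_{\zeta,y}\big).$$
If $(x,v)$ lies in the intersection, then (3.3) shows that $\theta(z,x)\in E_\tau(\eta,Y_1)$. A given direction $\theta(z,x)$ occurs for $O(1)$ points $\zeta$. In polar coordinates about $z$, the integrations over the radius and over $v$ contribute $O(Y_1^k\eta^2\cdot\eta^k)$.

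Now apply Lemma 2.4 with $\eta$ in place of $\kappa$ and with $Z=S$. Since $\eta^{n+1}(\eta Y_1)^k=1$, it gives $\sum_\tau|E_\tau(\eta,Y_1)|\ll R^2$. The claim follows.

**CLAIM C.** For $z\in\Omega_1$ and $\omega\in\mathcal E$ we have
$$\sum_\zeta\int_{\Gamma\backslash L}F^-_{\zeta,z,\omega}W_{\zeta,y}\ll R^2Y_2^k\eta^{n+3}\kappa^{-2}.$$

*Proof of Claim C.* We unfold $F^-_{\zeta,z,\omega}$ and estimate $W_{\zeta,y}$ at a point $(x,v)\in\mathcal S^-_{\zeta,z,\omega}$. For $\tau\in\Gamma$, let $I_\tau$ be the set of $|u'|\le C_0$ such that $\tau^{-1}(x,v)\in\mathcal S^-_{\zeta,(y,u'),\omega'}$ for some $\omega'$. For each $u'$ there are $O(1)$ possible $\omega'$.

The set $I_\tau$ has measure $O(\eta^2/\kappa^2)$. This is trivial if $\kappa\ll\eta$. Otherwise consider the function
$$u'\mapsto\rho((y,u'),\tau^{-1}x)-u'.$$
By Lemma 2.1 it is monotone, and on $I_\tau$ its derivative has size $\gg\kappa^2$. Its values on $I_\tau$ are $r_2+O(\eta^2)$, which gives the assertion.

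Suppose that $I_\tau$ is nonempty. Move from $(y,u')$ to $z=(y,u)$, using Lemma 2.1 and (2.2). We obtain
$$\theta(z,\tau^{-1}x)=-\theta(z,\zeta)+O(\kappa),\qquad\rho(\tau z,x)=r_2+u+O(\kappa^2),\qquad v=\theta(x,\tau z)+O(\eta).$$
Comparison with (3.4) shows that $\theta(z,x)\in E_\tau(\kappa,Y_2)$. The last relation always holds for $\tau=1$, which accounts for the constant in (3.5). Therefore
$$W_{\zeta,y}(x,v)\ll\eta^2\kappa^{-2}\,|\{\tau\in\Gamma:\theta(z,x)\in E_\tau(\kappa,Y_2)\}|.\tag{3.6}$$

Next we count the points $\zeta$ for which a given direction $\theta=\theta(z,x)$ can occur in (3.4). We have $\theta(z,\zeta)=t\omega-\theta+O(\eta)$ with $t\asymp\kappa$. Taking squared lengths gives
$$t=2\,\omega\cdot\theta+O(\eta/\kappa).$$
Put $\delta=\max(\kappa,\eta/\kappa)$. Then $|\omega\cdot\theta|\ll\delta$, so $\theta$ lies in a union $Z$ of $O(\delta\kappa^{-k})$ caps of radius $\kappa$. For given $\theta$, the number $t$ is confined to an interval of length $\ll\min(\kappa,\eta/\kappa)=\eta/\delta$. This leaves $O(1/\delta)$ possibilities for $\zeta$.

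By (3.6) and polar coordinates, the sum in the claim is
$$\ll\frac{\eta^2}{\kappa^2}\cdot Y_2^k\eta^{n+1}\cdot\frac1\delta\sum_\tau|E_\tau(\kappa,Y_2)\cap Z|.$$
Since $\kappa^{n+1}(\eta Y_2)^k=1$, Lemma 2.4 bounds the sum over $\tau$ by $O(\delta+\kappa^2R^2)=O(\delta R^2)$. This proves Claim C.

We now combine the claims. By Claim A and the Cauchy–Schwarz inequality,
$$N_\omega(z)^2\ll\eta^{-4n}\Big(\sum_\zeta\int_{\Gamma\backslash L}F^-_{\zeta,z,\omega}W_{\zeta,y}\Big)\Big(\sum_\zeta\int_{\Gamma\backslash L}(F^+_{\zeta,y})^2\frac{F^-_{\zeta,z,\omega}}{W_{\zeta,y}}\Big).$$
We bound the first bracket by Claim C. We sum the second over $\omega$ and integrate it over $z$, using the coordinates $(y,u)$ for each $\zeta$. By (3.5), the sum over $\omega$ and the integral over $u$ of the fraction give at most $1$. So Claim B applies, and the result is
$$\ll\eta^{-4n}\cdot R^2Y_2^k\eta^{n+3}\kappa^{-2}\cdot R^2Y_1^k\eta^{n+1}=R^4V\eta^{4-2n}\kappa^{-2}.\qquad∎$$

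## 4. Spectral estimates

Our aim here is Lemma 4.3. From now on we fix a real $\chi\in C_c^\infty(\mathbb H)$ equal to $1$ on $\Omega$, and a closed ball $\Omega_1\subseteq\mathbb H$ containing its support in the interior. Fourier transforms in $z$ and the norm $\|\cdot\|$ refer to $L^2(\mathbf R^n,dz)$.

**4.1. Smoothing.** Fix a real even Schwartz function $g$ whose Fourier transform $\hat g(t)=\int g(s)e^{-its}ds$ equals $1$ for $|t|\le1$. Fix a smooth $g_0$ supported in $[-1,1]$ and equal to $1$ near $0$. For $V^{1/2n}\le T\le V$ put $g_T(s)=Tg(Ts)g_0(s)$ and
$$N_T(z)=\int N(z,R-s)g_T(s)\,ds,\qquad h_T(t)=\int m_{R-s}(t)g_T(s)\,ds .$$
Thus $N_T$ is the diagonal of the automorphic kernel of a smooth, compactly supported radial function with spherical transform $h_T$.

**LEMMA 4.1.** *We have $h_T(t_j)=m_R(t_j)+O(1)$. For real $t$ and every $A$,*
$$h_T(t)\ll_A RV^{1/2}(1+|t|)^{-k/2-1}(1+|t|/T)^{-A}.$$

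*Proof.* Integrating $z_n^{k/2+it}$ over a ball gives
$$m_r(t)=c\int_{-r}^r(\cosh r-\cosh u)^{k/2}e^{itu}du,$$
where $c$ depends only on $n$. Let $a(x)=(1-e^{-x})^{k/2}$ for $x\ge0$. Choose a smooth $\sigma$ with $\sigma(u)+\sigma(-u)=1$ and $\sigma(u)=0$ for $u\le-1$. Since
$$\cosh r-\cosh u=\tfrac12e^r(1-e^{u-r})(1-e^{-u-r}),$$
we get for $r\ge2$
$$m_r(t)=c'e^{kr/2}\sum_\pm e^{\pm itr}G(r,\pm t),\qquad G(r,t)=\int_0^{r+1}a(x)a(2r-x)\sigma(r-x)e^{-itx}dx .$$
The amplitude is $x^{k/2}$ times a smooth function near $0$, and it has bounded derivatives elsewhere. Hence $\partial_r^iG\ll_ir(1+|t|)^{-k/2-1}$ for real $t$. The second assertion follows, using integration by parts in $s$ when $|t|\ge T$.

For $t=t_j$, the same formula bounds every $r$-derivative of $m_r(t_j)$ by $O(V^2)$ when $|r-R|\le1$. The integral of $g$ is $1$ and its higher moments vanish. So Taylor's formula gives the first assertion. ∎

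**4.2. Spectral windows of unit length.** Fix an even Schwartz function $\beta\ge0$ with compactly supported Fourier transform and with $\beta\ge1$ on $[-1,1]$. For $t\ge0$ let $\beta_t(s)=\beta(s-t)+\beta(s+t)$. Let $b_t$ and $q_t=b_t*b_t$ be the radial functions with spherical transforms $\beta_t$ and $\beta_t^2$.

We use the following standard facts (see [H], Chapter IV). The functions $b_t$ and $q_t$ are real, smooth and supported in a fixed ball. We have
$$q_t(r)=\int_0^\infty\beta_t(s)^2\varphi_s(r)p(s)\,ds,$$
where the Plancherel density satisfies $p^{(i)}(s)\ll_i(1+s)^{k-i}$.

Differentiating the first formula for $m_r$ above, and substituting $u=rx$, gives
$$\varphi_s(r)=\int_{-1}^1(1-x^2)^{k/2-1}c(r,x)e^{isrx}dx$$
with $c$ smooth. It follows that
$$q_t(r)\ll(1+t)^k,\qquad q_t'(r)\ll(1+t)^{k+1}.\tag{4.1}$$
Suppose that $r\ll1$ and $sr\gg1$. Separating the two endpoints expresses $\varphi_s(r)$ as a sum of two terms, each $e^{\pm isr}$ times a symbol of order $-k/2$ in $sr$ depending smoothly on $r$. We insert this in the integral for $q_t$ in the range $|s-t|\le t/2$; the remaining range decays rapidly in $t$. For $t\ge1$ and $r\gg1/t$ we obtain
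$$q_t(r)=\sum_\pm e^{\pm itr}a_\pm(t,r),\qquad\partial_t^i\partial_r^la_\pm\ll t^{k-i}r^{-l}(tr)^{-k/2}\quad(i,l\le1).\tag{4.2}$$

For $f\in L^2(\mathbf R^n)$ put
$$H_t(x,y)=\int b_t(\rho(x,z))\,b_t(\rho(y,z))\,\chi(z)f(z)\,dz .$$
This function is supported in a fixed compact set, and
$$I_t(f):=\iint|H_t|^2d\mu_xd\mu_y=\iint\chi(z)f(z)\,\chi(w)\overline{f(w)}\,q_t(\rho(z,w))^2\,dz\,dw .$$

**LEMMA 4.2.** *Let $\lambda\ge0$, and let $\hat f$ vanish for $|\xi|<\lambda$. For $U\ge1$ we have*
$$\int_0^UI_t(f)\,dt\ll\frac{U^n\log2U}{1+\lambda}\|f\|^2 .$$

*Proof.* Since $I_t\ge0$, it suffices to treat the range $t\le2$ and the smooth dyadic ranges. For a dyadic range put
$$Q(r)=\int\sigma(t/U)q_t(r)^2dt,$$
where $U\ge2$ and $\sigma\ge0$ is now a fixed bump function supported in $[1/2,4]$.

For $r\le1/U$, (4.1) gives $Q'(r)\ll U^{2n}$. For $r\ge1/U$, (4.2) gives
$$Q'(r)\ll U^{2k+1}r^{-1}(Ur)^{-k}=U^nr^{-n}.$$
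Here, when the derivative falls on $e^{\pm2itr}$, we integrate by parts once in $t$. As $Q$ has bounded support, we conclude that
$$\int(|Q|+|Q'|)r^kdr\ll U^n\log2U.$$
The corresponding bound for the range $t\le2$ is immediate from (4.1).

By Schur's test, the operator with kernel $\chi(z)\chi(w)Q(\rho(z,w))$ maps $L^2(\mathbf R^n)$ to the Sobolev space $H^1(\mathbf R^n)$ with norm $\ll U^n\log2U$. Since $\|f\|_{H^{-1}}\ll(1+\lambda)^{-1}\|f\|$, the lemma follows. ∎

**4.3. The smoothed error term.**

**LEMMA 4.3.** *For $\lambda\ge0$ and $V^{1/2n}\le T\le V$ we have*
$$\int_{|\xi|\ge\lambda}\big|\big(\chi(N_T-M)\big)^\wedge(\xi)\big|^2d\xi\ll\frac{R^3VT^k}{1+\lambda}+1 .$$

*Proof.* Let $G$ be a bounded, rapidly decreasing function on $[0,\infty)$. Let $K_G$ be the kernel of the operator on $L^2(\Gamma\backslash\mathbb H)$ which acts by $G(s)$ at the point $k^2/4+s^2$ of the spectrum, and by $0$ below $k^2/4$. This includes the continuous spectrum. By Lemma 4.1,
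$$N_T(z)-M(z,R)=K_{h_T}(z,z)+O(1)\qquad(z\in\Omega_1).$$
Write
$$h_T=\int_0^\infty\beta_t^2G_t\,dt,\qquad G_t=h_T\beta_t^{-2}\mathbf 1_{[t-1,t]},$$
and let $\mathfrak h(t)=\sup_{[t-1,t]}|h_T|$. We have $|G_t|^2\le\mathfrak h(t)^2\beta_t^2$, and the numbers $\beta_t(t_j)$ are real. So for $x$ in a compact set, (4.1) gives
$$\int_{\Gamma\backslash\mathbb H}|K_{G_t}(x,y)|^2d\mu_y\le\mathfrak h(t)^2\sum_{\gamma\in\Gamma}q_t(\rho(x,\gamma x))\ll\mathfrak h(t)^2(1+t)^k .$$
Let $f$ be as in Lemma 4.2. By the Cauchy–Schwarz inequality,
$$\int K_{\beta_t^2G_t}(z,z)\chi(z)f(z)\,dz=\iint K_{G_t}(x,y)H_t(x,y)\,d\mu_xd\mu_y\ll\mathfrak h(t)(1+t)^{k/2}I_t(f)^{1/2}.$$
By Lemmas 4.1 and 4.2, the integral of this over $1+t\asymp U$ is
$$\ll RV^{1/2}U^{k/2}(1+U/T)^{-A}\Big(\frac{\log2U}{1+\lambda}\Big)^{1/2}\|f\| .$$
We sum over dyadic $U$ and take the supremum over $\|f\|=1$. ∎

## 5. The remainder after smoothing

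In this section we reduce the estimation of $N-N_T$ to Lemma 3.1.

**5.1. The Fourier transform of one term.** Let $\Gamma_R$ be the set of $\gamma$ such that $|\rho_\gamma(z)-R|\le1$ for some $z\in\Omega_1$. It has $O(V)$ elements. Put
$$\psi(s)=\mathbf 1_{s\ge0}-\int_{-\infty}^sg(x)\,dx,\qquad\psi_{\gamma,T}(z)=\psi\big(T(R-\rho_\gamma(z))\big).$$
The function $\psi$ is bounded and rapidly decreasing. Its Fourier transform $\hat\psi(t)=(1-\hat g(t))/it$ vanishes for $|t|\le1$. On $\Omega_1$, up to a negligible error,
$$N(z,R)-N_T(z)=\sum_{\gamma\in\Gamma_R}\psi_{\gamma,T}(z).\tag{5.1}$$

For $\gamma\in\Gamma_R$, every derivative of $\rho_\gamma$ of positive order is uniformly bounded on $\Omega_1$. Indeed, in the hyperboloid model $\cosh\rho_\gamma$ is a quadratic form with coefficients $O(e^R)$, and its values on $\Omega_1$ are $\asymp e^R$.

**LEMMA 5.1.** *Let $0<\sigma\le1$, $T\sigma^2\ge V^\epsilon$ and $\gamma\in\Gamma_R$. Let $a$ be a smooth function supported in $\Omega_1$ whose derivatives of order $m$ are $O_m(\sigma^{-m})$. Suppose that*
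$$|\xi+t\nabla\rho_\gamma(z)|\gg\sigma|t|\qquad\text{for all }\xi\in\Xi,\ |t|\ge T,\ z\in\operatorname{supp}a.$$
*Then the $L^2(\Xi)$-norm of $(a\psi_{\gamma,T})^\wedge$ is negligible.*

*Proof.* The gradient of the phase $\xi\cdot z+t\rho_\gamma(z)$ has size $\gg\sigma(|t|+|\xi|)$, and its higher derivatives are $O(|t|)$. Repeated integration by parts gives
$$\int a(z)e^{-i(\xi\cdot z+t\rho_\gamma(z))}dz\ll_A\big(\sigma^2(|t|+|\xi|)\big)^{-A}.$$
Up to a constant factor, $(a\psi_{\gamma,T})^\wedge(\xi)$ is the integral of the left-hand side against $T^{-1}\hat\psi(t/T)e^{itR}\,dt$ over $|t|\ge T$. To justify this, first mollify $\psi$ and then pass to the limit; the set $\{\rho_\gamma=R\}$ has measure zero. Taking $A$ large proves the lemma. ∎

**5.2. Almost orthogonality.** Put $\kappa_j=2^jV^{-1/4n}$ for $0\le j\le J$, where $1/2<\kappa_J\le1$. Define $\eta_j$ and $T_j$ by
$$V\kappa_j^{n+1}\eta_j^{3n-1}=1,\qquad T_j=V^\epsilon\eta_j^{-2}.$$
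We have $\eta_0=\kappa_0$, and $\eta_j$ decreases with $j$. So every pair $(\eta_j,\kappa_j)$ satisfies (3.2). We assume $\epsilon<1/2$, so that $V^{1/2n}\le T_j\le V$.

Take a smooth dyadic partition of unity $\sum_{j=0}^J\pi_j(\nu)=1$ on the ball $|\nu|\le2$. The function $\pi_0$ is supported in $|\nu|\le2\kappa_0$, and for $j\ge1$ the function $\pi_j$ is supported in $\kappa_j/2\le|\nu|\le4\kappa_j$. The derivatives of $\pi_j$ of order $m$ are $O_m(\kappa_j^{-m})$. Put
$$\Phi_{j,T}(z)=\chi(z)\sum_{\gamma\in\Gamma_R}\pi_j(\nu_\gamma(z))\psi_{\gamma,T}(z),\qquad\mathcal M_j=V\eta_j^{4-2n}\kappa_j^{-2}.$$

**LEMMA 5.2.** *If $T_j\le T\le V$, then $\|\Phi_{j,T}\|^2\ll R^4\mathcal M_j$.*

*Proof.* We omit the index $j$. Write $\chi=\sum_B\chi_B$, where the $\chi_B$ are supported in boundedly overlapping Euclidean balls $B\subseteq\Omega_1$ of radius $\eta$, with derivatives of order $m$ of size $O_m(\eta^{-m})$.

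Fix $B$. To each $\gamma$ for which $\chi_B\,\pi(\nu_\gamma)$ is not identically zero we assign one $\omega\in\mathcal E$ such that
$$\operatorname{dist}(\nu_\gamma(z),\Lambda_\omega)\le C\eta\qquad\text{throughout }B.$$
This is possible for a suitable constant $C$, because $\nu_\gamma$ varies by $O(\eta)$ on $B$. For $j=0$ we also use $\kappa=\eta$. Let $\Phi_{B,\omega}$ be the sum of $\chi_B\pi(\nu_\gamma)\psi_{\gamma,T}$ over the elements assigned to $\omega$.

Let $C'$ be a large constant, and suppose that $\xi$ makes an angle at least $C'\eta/\kappa$ with the line $\mathbf R\omega$. By (3.1), the distance from $t\nabla\rho_\gamma(z)$ to the line $\mathbf R\xi$ is then $\gg\eta|t|$ for these elements. So Lemma 5.1 applies with $\sigma=\eta$. It shows that $\hat\Phi_{B,\omega}$ is negligible in $L^2$ outside the double cone of angle $C'\eta/\kappa$ about $\mathbf R\omega$.

These cones have bounded overlap as $\omega$ runs over $\mathcal E$. The bounded overlap of the balls and Plancherel's theorem therefore give
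$$\|\Phi_{j,T}\|^2\ll\sum_B\Big\|\sum_\omega\Phi_{B,\omega}\Big\|^2\ll1+\sum_B\sum_\omega\|\Phi_{B,\omega}\|^2 .$$
Since $T\eta^2\ge V^\epsilon$, the terms with $|\rho_\gamma(z)-R|>\eta^2$ are negligible. Apart from them, $\Phi_{B,\omega}(z)\ll N_\omega(z)$ on $B$. Lemma 3.1 completes the proof. ∎

## 6. Conclusion

**6.1. Choice of the smoothing for each frequency.** Put $E=\chi\cdot\big(N(\cdot,R)-M(\cdot,R)\big)$. By (3.1) there is a constant $c>0$ with $|\nabla\rho_\gamma|\ge2c|\nu_\gamma|$ on $\Omega_1$. Let
$$\lambda_{-1}=0,\qquad\lambda_j=c\kappa_jT_j\quad(0\le j<J),\qquad\lambda_J=\infty,$$
and let $\Xi_j=\{\xi:\lambda_{j-1}\le|\xi|<\lambda_j\}$. These sets partition $\mathbf R^n$.

To estimate $\hat E$ on $\Xi_j$ we take $T=T_j$. By (5.1), up to a negligible error,
$$E=\chi(N_{T_j}-M)+\sum_{i=0}^J\Phi_{i,T_j}.\tag{6.1}$$

We apply Lemma 4.3 to the first term. For $j=0$ we have $VT_0^k=V^{k\epsilon}\mathcal M_0$, because $\kappa_0=\eta_0$. For $j\ge1$ we have $\lambda_{j-1}\asymp\kappa_jT_j$, so
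$$\frac{VT_j^k}{\lambda_{j-1}}\ll V^{1+k\epsilon}\eta_j^{4-2n}\kappa_j^{-1}\le V^{k\epsilon}\mathcal M_j .$$

Next let $i>j$. On the support of $\pi_i(\nu_\gamma)$ we have $|\nu_\gamma|\ge\kappa_j$. Hence
$$|\xi+t\nabla\rho_\gamma|\ge c\kappa_j|t|\qquad\text{for }\xi\in\Xi_j,\ |t|\ge T_j.$$
Since $T_j\kappa_j^2\ge V^\epsilon$, Lemma 5.1 with $\sigma=\kappa_j$ shows that these terms of (6.1) are negligible on $\Xi_j$.

For $i\le j$ we have $T_j\ge T_i$, so Lemma 5.2 applies. As $J\ll R$, we have proved
$$\int_{\Xi_j}|\hat E(\xi)|^2d\xi\ll R^6V^{k\epsilon}\max_{i\le j}\mathcal M_i.\tag{6.2}$$

**6.2. Proof of Theorem 1.1.** Under the relation $V\kappa^{n+1}\eta^{3n-1}=1$, the expression $V\eta^{4-2n}\kappa^{-2}$ is a power of $V$ times a power of $\kappa$. Its maximum on $V^{-1/4n}\le\kappa\le1$ is therefore attained at an endpoint. At $\kappa=\eta=V^{-1/4n}$ its value is
$$V^{1+\frac{2n-2}{4n}}=V^{\frac{3n-1}{2n}},$$
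and at $\kappa=1$ its value is
$$V^{1+\frac{2n-4}{3n-1}}=V^{\frac{5n-5}{3n-1}}.$$
Thus $\mathcal M_i\le V^{2c_n}$ for every $i$. Summing (6.2) over $j$ and using Plancherel's theorem gives
$$\|E\|^2\ll R^7V^{2c_n+k\epsilon}.$$
Since $\chi=1$ and $d\mu\asymp dz$ on $\Omega$, and $\epsilon$ is arbitrary, Theorem 1.1 follows. ∎

**6.3. Proof of Theorem 1.2.** Take $\Omega=\operatorname{supp}f$. The integral to be estimated is $\int E(z)f(z)z_n^{-n}dz$. The Fourier transform of $f(z)z_n^{-n}$ decays rapidly, and $\lambda_0\gg V^{1/4n}$. Since $\|E\|\ll V$, only the frequencies in $\Xi_0$ contribute, up to a negligible error. By (6.2) with $j=0$, their contribution is
$$\ll R^3V^{k\epsilon/2}\mathcal M_0^{1/2}=R^3V^{\frac{3n-1}{4n}+\frac{k\epsilon}2}.$$
This proves Theorem 1.2. ∎
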